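\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\rr{\mathbb R}
\def\rd{\mathbb R^d}
\def\rmd{\mathbb R^{md}}
\def\E{\mathbb E}
\def\N{\mathcal N}
\def\M{\mathcal M}
\def\I{\mathcal I}
\def\PP{\mathcal P}
\def\Q{\mathcal Q}
\def\one{\mathbf 1}
\def\ep{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}

\begin{document}
\title[Multilinear operators with arbitrary singular sets]
{Characterization of boundedness of multilinear pseudodifferential operators with arbitrary singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

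\begin{abstract}
We study multilinear pseudodifferential operators whose symbols obey weighted Mikhlin estimates away from an arbitrary closed set of frequencies. Their boundedness on Lebesgue spaces is characterized, up to logarithmic factors that cannot be dropped, by an inequality counting points in Cartesian products. For closed subsets of nondegenerate manifolds, up to and including the critical dimension, we obtain an exact characterization: boundedness is equivalent to a porosity condition, and it improves by itself to an open range of exponents. In particular, a closed subset of the singular plane of the trilinear Hilbert transform admits a Mikhlin multiplier theorem if and only if it is porous in that plane.
\end{abstract}
\maketitle

\section{INTRODUCTION}

Fix $m\ge2$ and $d\ge1$. For $\xi=(\xi_1,\dots,\xi_m)\in\rmd$ put $\xi_0=\xi_1+\dots+\xi_m$ and $\pi_j\xi=\xi_j$, $0\le j\le m$. A bounded symbol $\sigma$ defines, on Schwartz functions, the operator
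\[
K_\sigma\vec f(x)=\int_{\rmd}\sigma(x,\xi)\prod_{j=1}^m\widehat{f_j}(\xi_j)\,e^{2\pi ix\cdot\xi_0}\,d\xi .
\]
The number $\langle K_\sigma\vec f,f_0\rangle$ is the pairing of $\sigma$ with the multilinear Rihaczek distribution of $f_0,\dots,f_m$. A central question is how irregular $\sigma$ may be in the estimate
\begin{equation}\label{bd}
\|K_\sigma\vec f\|_{L^p}\lesssim\prod_{j=1}^m\|f_j\|_{L^{p_j}},\qquad \frac1p=\sum_{j=1}^m\frac1{p_j}.
\end{equation}

One line of work measures the symbol at a single scale. It starts from Sj\"ostrand's class \cite{Sj} and includes \cite{BGHO,CN}. For symbols in modulation spaces, Guo and Zhao \cite{GZ} reduced boundedness on Wiener amalgam spaces to a local estimate and a discrete inequality. They also found the sharp exponents and a self-improvement property. Discrete inequalities likewise govern classes of type $S_{0,0}$, see \cite{KMT,GHS,GHHP}. These results are sharp, but they do not reach singular integrals, whose symbols live on infinitely many scales.

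A second line of work treats Mikhlin multipliers with a singular set $\Gamma$, that is,
\begin{equation}\label{mik}
|\partial^\alpha\sigma(\xi)|\le C_\alpha\dist(\xi,\Gamma)^{-|\alpha|}.
\end{equation}
Here $\Gamma$ is a point in the theorem of Coifman and Meyer \cite{CM}, a line in the work of Lacey--Thiele \cite{LT} and Gilbert--Nahmod \cite{GN}, and a curve in \cite{Mu}. Muscalu, Tao and Thiele \cite{MTT} treated nondegenerate subspaces of dimension less than $(m+1)/2$ for $d=1$. Demeter, Pramanik and Thiele \cite{DPT} treated generic subspaces of dimension less than $(m+1)d/2$. Recent results on fractional rank and on degenerate subspaces are due to Zhang \cite{Zh} and Vandanjon \cite{Va}. The value $(m+1)d/2$ is the critical dimension, and the trilinear Hilbert transform lies there; see \cite{DT}. Each of these theorems is a sufficient condition for a prescribed geometry. Arbitrary families of disjoint squares, with coefficients in $\ell^q$ and $q<2$, were considered by Benea and Bernicot \cite{BB}.

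In this paper we ask which singular sets, and which weights, are admissible at all. Let $\delta:\rmd\to[0,\infty)$ be $1$-Lipschitz and $\Omega=\{\delta>0\}$. Let $w\ge0$ be bounded and measurable on $\Omega$, with $w(\zeta)\sim w(\xi)$ whenever $|\zeta-\xi|\le\delta(\xi)/2$. For $0<\kappa\le1$, the class $S_\kappa(\delta,w)$ consists of the symbols that are smooth on $\rd\times\Omega$, vanish elsewhere, and satisfy
\[
|\partial_\xi^\alpha\sigma(x,\xi)|\le C_\alpha\,w(\xi)\,\delta(\xi)^{-|\alpha|},
\qquad
\operatorname{supp}\widehat{\sigma(\cdot,\xi)}\subset B(0,\kappa\delta(\xi)).
\]
The second requirement is the usual paradifferential one, and it is void for multipliers. For a nonempty closed set $\Gamma$ we write $S_\kappa(\Gamma)$ when $\delta=\dist(\cdot,\Gamma)$ and $w=1$. A class is \emph{bounded at} $(p_1,\dots,p_m)$ if \eqref{bd} holds for each of its symbols. The tuple is a \emph{Banach tuple} if $1<p,p_1,\dots,p_m<\infty$.

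A finite set $X\subset\Omega$ is \emph{$L$-separated} if $|\xi-\zeta|>L\max(\delta(\xi),\delta(\zeta))$ for distinct $\xi,\zeta\in X$. It is \emph{$\kappa$-carried} by finite sets $A_0,\dots,A_m\subset\rd$ if $\dist(\xi_j,A_j)\le\kappa\delta(\xi)$ for all $\xi\in X$ and $0\le j\le m$. For real $N_j\ge1$ define
\[
\N_{\kappa,L}(N_0,\dots,N_m)=\sup_X\sum_{\xi\in X}w(\xi),
\]
where $X$ runs over the $L$-separated sets that are $\kappa$-carried by sets with $\#A_j\le N_j$.

\begin{theorem}[First characterization]\label{thm1}
Let $(\delta,w)$ be as above.
\begin{enumerate}
\item If $S_\kappa(\delta,w)$ is bounded at some Banach tuple, then for some $\kappa'>0$ and all $L\ge1$,
\begin{equation}\label{nec}
\N_{\kappa',L}(N_0,\dots,N_m)\lesssim\prod_{j=0}^mN_j^{1/2}.
\end{equation}
\item Let $1<r_0,\dots,r_m\le2$. Suppose that for some $0<\kappa\le1$ and $L\ge1$,
\begin{equation}\label{suf}
\N_{\kappa,L}(N_0,\dots,N_m)\lesssim\prod_{j=0}^m\frac{N_j^{1/r_j'}}{(\log 2N_j)^{3}}.
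\end{equation}
Then there is $\kappa'>0$ such that every $\sigma\in S_{\kappa'}(\delta,w)$ satisfies
\begin{equation}\label{max}
|\langle K_\sigma\vec f,f_0\rangle|\lesssim\int_{\rd}\prod_{j=0}^m\M_{r_j}f_j\,dx ,
\end{equation}
and \eqref{bd} holds whenever $r_j<p_j\le\infty$ and $0<p<r_0'$.
\end{enumerate}
\end{theorem}

For $r_j=2$ the two conditions differ only by logarithms. These cannot be removed, although we do not claim that the power $3$ is optimal. Remark \ref{ex} explains this. It also shows how the Lacey--Thiele theorem, and a version of \cite{GHS,GHHP} with arbitrary scales, follow from short counts.

Our second theorem has no logarithmic gap. Let $\Sigma\subset\rmd$ be a linear subspace or a compact $C^1$ submanifold. A nonzero subspace $V$ of a tangent space of $\Sigma$ is called \emph{tangent}. We assume
\begin{equation}\label{H}
\dim V\le\frac12\sum_{j=0}^m\dim\pi_jV\quad\text{for all tangent }V,\text{ strictly if }\dim V=1 .
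\end{equation}
A tangent $V$ is \emph{critical} if equality holds. We say that $\Gamma$ is \emph{porous along $V$} if there is $\tau>0$ such that every disc $\zeta+(V\cap B(0,s))$, with $\zeta\in\rmd$ and $s>0$, contains a point at distance at least $\tau s$ from $\Gamma$.

\begin{theorem}[Exact characterization and self-improvement]\label{thm2}
Assume \eqref{H}, and let $\Gamma\subset\Sigma$ be closed and nonempty. The following statements are equivalent.
\begin{enumerate}[(i)]
\item For some $\kappa>0$, the class $S_\kappa(\Gamma)$ is bounded at some Banach tuple.
\item $\Gamma$ is porous along every critical subspace.
\item $\N_{1,L}(N_0,\dots,N_m)\lesssim\prod_jN_j^\theta$ for some $L\ge1$ and $\theta<1/2$.
\item There are $\kappa>0$ and $1<r<2$ such that $S_\kappa(\Gamma)$ is bounded whenever $r<p_j\le\infty$ and $0<p<r'$.
\end{enumerate}
\end{theorem}

The main point is that critical subspaces are allowed. In dimension one the characterization persists for multipliers.

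\begin{corollary}[Multipliers at the critical dimension]\label{cor}
Let $d=1$ and $m=2k-1\ge3$. Let $W\subset\rr^m$ be a $k$-dimensional subspace on which any $k$ of $\xi_0,\dots,\xi_m$ are coordinates, and let $\Gamma\subset W$ be closed and nonempty. The class of multipliers \eqref{mik} is bounded at some Banach tuple if and only if $\Gamma$ is porous along $W$. In that case it is bounded in the range of Theorem \ref{thm2}(iv).
\end{corollary}

By \cite{Lu}, this porosity means that $\Gamma$ has Assouad dimension less than $k$. The corollary applies to the plane $\xi_1+2\xi_2+3\xi_3=0$ of the trilinear Hilbert transform. In that plane a Sierpi\'nski carpet is an admissible singular set, and so is a family of parallel lines indexed by the middle-thirds Cantor set. The whole plane is not. This is consistent with the bound for the transform itself announced in \cite{OA}, which concerns one particular multiplier. The triangular Hilbert transform violates the strict part of \eqref{H} and is not covered.

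Several ingredients are borrowed. The selection of trees comes from \cite{LT,MTT}, and their pointwise counting from \cite{DPT}. Exponential estimates combined with a union bound go back to Carleson \cite{Ca}. The passage from local estimates to \eqref{max} follows \cite{CDO,BM}, and random test functions play the same role as in \cite{GZ}. There are two new steps. The first is a random sampling argument, which converts \eqref{suf} into an estimate over all scales. The second is a compactness argument, which shows that if counting gives no power saving, then a blow-up of $\Gamma$ supports a Gaussian measure. Its last part adapts the heat flow analysis of Brascamp--Lieb extremizers \cite{CLL,BCCT}. Power savings for fractal sets are familiar from \cite{DZ,BD}. There the saving is a power of the scale, whereas here it has to be a power of the cardinality.

The paper is arranged as follows. Section 2 collects the tools. Section 3 decomposes the wave packet coefficients of a function at each point. Theorem \ref{thm1} is proved in Section 4. Section 5 establishes the power saving, and Section 6 contains the proofs of Theorem \ref{thm2} and Corollary \ref{cor}.

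\textbf{Notations:} We write $|\cdot|$ for the maximum norm, $B(x,s)$ for its closed balls, and $\|\cdot\|$ for a Euclidean norm. Distances are taken in $|\cdot|$, and $\langle x\rangle=(1+\|x\|^2)^{1/2}$. The Hardy--Littlewood maximal operator is $\M$, and $\M_rf=(\M|f|^r)^{1/r}$. The spectrum of a function is the support of its Fourier transform. Implicit constants may depend on $m,d,\kappa,L$, the exponents, and the constants in the hypotheses.

\section{PRELIMINARIES}

\subsection{Time-frequency representations}
Put $D=2d(m+1)$ and $\rho=4(m+1)$. For a dyadic cube $I\subset\rd$ with center $x_I$ and side $\ell(I)$, and a bounded function $f$, let
\[
\chi_I(x)=\Big\langle\frac{x-x_I}{\ell(I)}\Big\rangle^{-D},\qquad
[f]_{r,I}=\Big(\frac1{|I|}\int|f|^r\chi_I\Big)^{1/r}.
\]
Note that $1/\chi_I$ is a polynomial. For $r\ge1$, $y\in\rd$ and $I\subset J$ we have
\begin{gather}
[f]_{r,I}\lesssim\langle(y-x_I)/\ell(I)\rangle^{d}\,\M_rf(y),\label{t1}\\
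\chi_I\lesssim\chi_J\ \text{ on }\rd,\qquad
\chi_I\lesssim(\ell(I)/\ell(J))^D\chi_J\ \text{ outside }3J.\label{t2}
\end{gather}

\begin{definition}
A \emph{cell} is a pair $\omega=(c_\omega,\ell_\omega)$ with $\ell_\omega\in2^{\mathbb Z}$ and $c_\omega\in\ell_\omega\mathbb Z^d$. A \emph{tile} $P$ consists of a cell $(c_P,\ell_P)$ and a dyadic cube $I_P$ of side $1/\ell_P$. A \emph{wave packet} for $P$ is a function $\varphi$ with spectrum in $B(c_P,\rho\ell_P)$ and $|\varphi|\le|I_P|^{-1}\chi_{I_P}^2$. We set $a_f(P)=\sup_\varphi|\langle f,\varphi\rangle|$, which is sublinear in $f$.
\end{definition}

\subsection{Three classical estimates}
The first is the dyadic John--Nirenberg inequality.

\begin{lemma}\label{JN}
Let $b_I\ge0$ be nonzero for finitely many dyadic cubes, and let $F_J=\sum_{I\subset J}b_I\one_I$. Suppose that $|\{F_J>B\}|\le|J|/2$ whenever $b_J\ne0$. Then $\int F_J^q\le(CqB)^q|J|$ for all dyadic $J$ and $q\ge1$.
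\end{lemma}
\begin{proof}
The hypothesis gives $b_I\le B$, and it extends to all $J$ by passing to maximal cubes. Stop at the maximal cubes on which the partial sum exceeds $B$. There the partial sum is at most $2B$, and these cubes cover at most half of $J$. Iterating, we get $|\{F_J>2nB\}|\le2^{-n}|J|$.
\end{proof}

From now on $\Lambda\ge8\rho$ is a constant, chosen in Section 4, on which implicit constants may depend.

\begin{lemma}\label{CZ}
Let $\eta\in\rd$ and let $J$ be dyadic. Let $F=\sum a_f(P)^2\one_{I_P}$, summed over a finite set of tiles with $I_P\subset J$ and $2\rho\ell_P\le|\eta-c_P|\le\Lambda\ell_P$. Then $|\{F>C[f]_{1,J}^2\}|\le|J|/2$.
\end{lemma}
\begin{proof}
There are $O(1)$ such tiles over each cube. By \eqref{t2}, the part of $f$ outside $3J$ has coefficients $\lesssim(\ell(I_P)/\ell(J))^{D-d}[f]_{1,J}$, and these are summable at each point.

For $f\one_{3J}$, choose wave packets $\varphi_P$ attaining half of each supremum, and modulate so that $\eta=0$. Then $\varphi_P$ has spectrum in an annulus of radius $\sim\ell_P$. In particular $|\nabla\varphi_P|\lesssim\ell_P|I_P|^{-1}\chi_{I_P}^2$. Hence $g\mapsto(\langle g,\varphi_P\rangle\one_{I_P})_P$ is bounded from $L^2$ to $L^2(\ell^2)$, and its kernel satisfies H\"ormander's condition. It is therefore of weak type $(1,1)$, and the claim follows.
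\end{proof}

\begin{lemma}[Geometric Brascamp--Lieb inequality, see \cite{Ball,Bar}]\label{BL}
Let $\Pi_j$ be orthogonal projections of a Euclidean space $V$ with $\sum_j\Pi_j=2\,\mathrm{Id}$. If $g_j$ is a probability density on $\Pi_jV$ for each $j$, then $\int_V\prod_jg_j(\Pi_jz)^{1/2}\,dz\le1$.
\end{lemma}

\section{Pointwise decomposition in the time-frequency plane}

The aim of this section is to show that the coefficients of height $2^{-k}$ above a given point gather around about $2^{kr'}$ frequencies.

\begin{definition}
Let $N\ge1$. A finitely supported function $a$ from cells to $[0,1]$ is an \emph{$N$-atom} if the following hold.
\begin{enumerate}
\item[(A1)] For each $\eta\in\rd$, the sum of $a(\omega)^2$ over the cells with $3\rho\ell_\omega\le|\eta-c_\omega|\le\Lambda\ell_\omega/2$ is at most $1$.
\item[(A2)] There is $A\subset\rd$ with $\#A\le N$ such that $\dist(c_\omega,A)\le\Lambda\ell_\omega$ on the support of $a$, and the sum of $a(\omega)^2$ over the cells with $\dist(c_\omega,A)\ge2\rho\ell_\omega$ is at most $N$.
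\end{enumerate}
\end{definition}

Throughout the section, $1<r\le2$, $\I$ is a finite family of dyadic subcubes of a dyadic cube $J$, and $[f]_{r,I}\le1$ for all $I\in\I$. All tiles have $I_P\in\I$.

\begin{proposition}[Pointwise decomposition]\label{dec}
Let $\PP$ be a finite set of tiles. For $x\in J$ put $a_x(\omega)=a_f(P)$ if $P=(I,\omega)\in\PP$ with $x\in I$, and $a_x(\omega)=0$ if there is no such tile. Then $a_x=\sum_{k\ge0}S_k(x)\,a_{x,k}$, where $a_{x,k}$ is an $N_k(x)$-atom and, for every $1\le q<\infty$,
\[
\|S_k\|_{L^q(J,dx/|J|)}\lesssim_q(k+1)^{1/2}2^{-k},\qquad
\|N_k\|_{L^q(J,dx/|J|)}\lesssim_q2^{kr'}.
\]
\end{proposition}

\subsection{Selection of trees}
A \emph{top} is a pair $T=(I_T,\eta_T)\in\I\times\rd$. A tile $P$ is \emph{under} $T$ if $I_P\subset I_T$ and $|\eta_T-c_P|\le\Lambda\ell_P$. It is \emph{lacunary for} $T$ if in addition $|\eta_T-c_P|\ge2\rho\ell_P$. Define
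\[
\size_g(\PP)^2=\sup_T\frac1{|I_T|}\sum_{P\in\PP\text{ lacunary for }T}|I_P|\,a_g(P)^2 .
\]
Every tile is lacunary for some top with $I_T=I_P$. With Lemmas \ref{CZ} and \ref{JN}, this gives
\begin{equation}\label{size}
\max_{P\in\PP}a_g(P)\le\size_g(\PP)\lesssim\max_{I\in\I}[g]_{1,I}.
\end{equation}

\begin{lemma}\label{energy}
Suppose $\size_f(\PP)\le2\lambda$. There is a finite family of tops such that the tiles under none of them have size at most $\lambda$, and
\[
\sum_{T:\,I_T\subset J'}|I_T|\lesssim\lambda^{-r'}|J'|\qquad(J'\in\I).
\]
\end{lemma}
\begin{proof}
\textbf{Step 1: selection.} Treat the $2d$ signed coordinate vectors $e$ in turn. For a top $T$, let $T^\circ$ be the set of remaining tiles under $T$ with $(c_P-\eta_T)\cdot e\ge2\rho\ell_P$. The tops satisfying
\begin{equation}\label{sel}
\sum_{P\in T^\circ}|I_P|\,a_f(P)^2\ge\lambda^2|I_T|/(2d)
\end{equation}
form a compact set. As long as it is nonempty, select a top with maximal $\eta_T\cdot e$, record $T^\circ$, and remove all tiles under $T$. At the end the size is at most $\lambda$.

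Fix $e$. For selected tops $T,T'$ and tiles $P\in T^\circ$, $P'\in T'^\circ$, we claim that
\begin{equation}\label{disj}
\ell_{P'}\ge4\Lambda\ell_P,\quad|c_P-c_{P'}|\le\tfrac32\rho\ell_{P'}
\quad\Longrightarrow\quad I_{P'}\cap I_T=\emptyset .
\end{equation}
Indeed, $|\eta_T-c_{P'}|<2\rho\ell_{P'}$, so $\eta_T\cdot e>\eta_{T'}\cdot e$ and $T$ was selected before $T'$. As $P'$ was not removed then, $I_{P'}\not\subset I_T$. Since $I_{P'}$ is the smaller cube, \eqref{disj} follows.

\textbf{Step 2: truncation.} Fix $J'\in\I$ and keep only the tops with $I_T\subset J'$. Let $g=f\one_{\{|f|\le t\}}$, where $t^{1-r}=c\lambda$. Then $[f-g]_{1,I}\le t^{1-r}$ for $I\in\I$. For small $c$, \eqref{size} gives $\size_{f-g}(\PP)\le\lambda/(4d)$. Put $a_P=a_g(P)$. Then $a_P\le3\lambda$, and \eqref{sel} gives
\begin{equation}\label{En}
\mathcal E:=\sum_T\sum_{P\in T^\circ}|I_P|a_P^2\gtrsim\lambda^2\sum_T|I_T| .
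\end{equation}
Choose wave packets with $\langle g,\varphi_P\rangle\ge a_P/2$, and let $\psi_P=\varphi_P/\chi_{J'}$. Multiplication by a polynomial does not enlarge the spectrum, and $|\psi_P|\lesssim|I_P|^{-1}\chi_{I_P}$ by \eqref{t2}. Moreover,
\begin{equation}\label{CS}
\mathcal E\le2\|g\chi_{J'}\|_2\,\Big\|\sum_T\sum_{P\in T^\circ}|I_P|a_P\psi_P\Big\|_2 .
\end{equation}

\textbf{Step 3: almost orthogonality.} Expand the square of the last norm. For $\ell_{P'}\ge\ell_P$ we have $|\langle\psi_P,\psi_{P'}\rangle|\lesssim|I_P|^{-1}\chi_{I_P}(x_{I_{P'}})$, and this inner product vanishes unless $|c_P-c_{P'}|\le\rho(\ell_P+\ell_{P'})$. By Schur's test, the pairs with $\ell_{P'}<4\Lambda\ell_P$ contribute $O(\mathcal E)$.

Fix $P\in T^\circ$ and consider the remaining tiles $P'$ that interact with it. By \eqref{disj}, their cubes avoid $I_T$. If two of them satisfy $\ell_{P''}\ge4\Lambda\ell_{P'}$, then $|c_{P'}-c_{P''}|\le\frac32\rho\ell_{P''}$, so their cubes are disjoint by \eqref{disj}. Hence the cubes $I_{P'}$ have bounded overlap, and the remaining pairs contribute at most a constant times
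\[
\lambda^2\sum_T\sum_{P\in T^\circ}\int_{\rd\setminus I_T}\chi_{I_P}
\lesssim\lambda^2\sum_T\sum_{n\ge0}2^{-n}|I_T|\lesssim\mathcal E .
\]
Here the tiles were grouped according to $\ell(I_P)=2^{-n}\ell(I_T)$. Now \eqref{CS} yields $\mathcal E\lesssim\|g\chi_{J'}\|_2^2\le t^{2-r}|J'|$. Since $\lambda^{-2}t^{2-r}\sim\lambda^{-r'}$, the lemma follows from \eqref{En}.
\end{proof}

\subsection{Proof of Proposition \ref{dec}}
By \eqref{size}, $\size_f(\PP)\lesssim1$. Iterating Lemma \ref{energy}, we split the tiles with $a_f(P)\neq0$ into sets $\PP_k$, $k\ge0$. Here $\size_f(\PP_k)\lesssim2^{-k}$, and each tile of $\PP_k$ is under a member of a family $\mathbf T_k$ of tops. Let $N_k=1+\sum_{T\in\mathbf T_k}\one_{I_T}$. Its estimate follows from Lemma \ref{energy}, Chebyshev's inequality and Lemma \ref{JN}.

For $T\in\mathbf T_k$ let $F_T=\sum a_f(P)^2\one_{I_P}$, summed over all $P\in\PP_k$ that are lacunary for $T$. The size bound and Lemma \ref{JN} give $\int F_T^s\le(Cs4^{-k})^s|I_T|$. Taking $s=q+k$ and summing over $T$, we obtain
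\[
\big\|\max_TF_T\big\|_{L^s(J,dx/|J|)}\le Cs4^{-k}\,(C2^{kr'})^{1/s}\lesssim_q(k+1)4^{-k}.
\]
Set $S_k=C(4^{-k}+\max_TF_T)^{1/2}$ with $C$ large. Let $a_{x,k}$ be the part of $a_x$ coming from $\PP_k$, divided by $S_k(x)$. Then $a_{x,k}\le1$, and (A2) holds with $A=\{\eta_T:T\in\mathbf T_k,\ x\in I_T\}$.

To check (A1), fix $\eta$. Among the tiles contributing to the sum, take one with the least $\ell_P$, say $\ell_*$. It is under some $T\in\mathbf T_k$, and $|\eta-\eta_T|\le2\Lambda\ell_*$. Every contributing tile with $\ell_P\ge2\Lambda\ell_*$ is then lacunary for $T$, because its cube contains $x$ and is smaller than $I_T$. These tiles contribute at most $F_T(x)/S_k(x)^2$. There are $O(1)$ others, each contributing $O(4^{-k})/S_k(x)^2$. This proves (A1). \qed

\section{First characterization: counting in the frequency space}

In Subsections 4.1 and 4.2 we assume \eqref{suf} and fix
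\[
\ep=\frac{\kappa}{6m\rho},\qquad\Lambda=\frac{6mL}{\ep},\qquad\kappa'=\frac\ep6 .
\]
Let $\Q$ be the family of maximal dyadic cubes $Q=c_Q+[0,\ell_Q)^{md}$ with $\ell_Q\le\ep\delta(c_Q)$. They partition $\Omega$, and
\begin{equation}\label{wh}
\ell_Q\le\ep\delta(c_Q)<3\ell_Q .
\end{equation}
Write $w_Q=w(c_Q)$, and let $Q_j$ be the cell $(\pi_jc_Q,\ell_Q)$ for $0\le j\le m$.

\subsection{A sampling inequality}
The next lemma removes the separation required in \eqref{suf}.

\begin{lemma}\label{samp}
If $a_j$ is an $N_j$-atom for $0\le j\le m$, then
\[
\sum_{Q\in\Q}w_Q\prod_{j=0}^ma_j(Q_j)\lesssim\prod_{j=0}^m\frac{N_j^{1/r_j'}}{(\log2N_j)^2}.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1: classes.} Only finitely many cubes contribute. Assign to each an index $j_0$ minimizing $a_j(Q_j)$. Put $b_Q=\min_{j\ne j_0}a_j(Q_j)$, and define the integer $i\ge0$ by
\[
2^{-i-1}b_Q<a_{j_0}(Q_{j_0})\le2^{-i}b_Q .
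\]
Then $\prod_ja_j(Q_j)\le2^{-i}b_Q^2$. Fix $j_0$ and $i$, and consider only the corresponding cubes. Let $\lambda_{j_0}=4^{i+1}$ and $\lambda_j=1$ for $j\ne j_0$. We shall prove
\begin{equation}\label{cl}
\sum_Qw_Qb_Q^2\lesssim\N_{\kappa,L}(C\lambda_0N_0,\dots,C\lambda_mN_m).
\end{equation}
This implies the lemma, because $2^{-i}4^{i/r_{j_0}'}\le1$ and $\sum_{i\ge0}(i+\log2N)^{-3}\lesssim(\log2N)^{-2}$.

\textbf{Step 2: conflicts.} Two distinct cubes \emph{conflict} if $|c_Q-c_{Q'}|\le L\max(\delta(c_Q),\delta(c_{Q'}))$. Each cube conflicts with $O(1)$ cubes whose value of $\delta$ is within a factor $3$ of its own. After splitting into $O(1)$ families, we may assume that there are no conflicts of this kind. Write $Q\prec Q'$ if the cubes conflict and $\delta(c_{Q'})>3\delta(c_Q)$. Then $\ell_{Q'}>\ell_Q$ by \eqref{wh}. Since $\delta$ is $1$-Lipschitz,
\[
3m\rho\,\ell_{Q'}\le\tfrac12\delta(c_{Q'})\le|c_Q-c_{Q'}|\le\Lambda\ell_{Q'}/(2m).
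\]
Each of the $m+1$ vectors $\pi_j(c_Q-c_{Q'})$ is a signed sum of the others. Hence at least two of them have length at least $3\rho\ell_{Q'}$, and one of these has index $j\ne j_0$. All of them have length at most $\Lambda\ell_{Q'}/2$. There are $O(1)$ cubes $Q'\succ Q$ of each side length. Applying (A1) with $\eta=\pi_jc_Q$, $j\neq j_0$, we get
\begin{equation}\label{chain}
\sum_{Q'\succ Q}b_{Q'}^2\le C_0 ,
\end{equation}
where we may take $C_0\ge1$.

\textbf{Step 3: sampling.} Let $U_\ell$, $\ell\in2^{\mathbb Z}$, be independent and uniform on $(0,1)$. Note that there is one variable for each scale, shared by all cubes of that scale. Call $Q$ \emph{active} if $U_{\ell_Q}\le b_Q^2/(4C_0)$. Let $X$ be the set of points $c_Q$ such that $Q$ is active and no $Q'\succ Q$ is active. Then $X$ is $L$-separated.

Let $A_j$ be the set given by (A2). Enlarge it to $A_j'$ by adding $c_\omega$ for every cell with
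\[
\dist(c_\omega,A_j)\ge2\rho\ell_\omega\qquad\text{and}\qquad U_{\ell_\omega}\le\lambda_ja_j(\omega)^2 .
\]
If $Q$ is active, then for each $j$ either $\pi_jc_Q\in A_j'$ or $\dist(\pi_jc_Q,A_j)<2\rho\ell_Q\le\kappa\delta(c_Q)$. So $X$ is $\kappa$-carried by $A_0',\dots,A_m'$. By (A2), the expected number of cells added for the index $j$ is at most $\lambda_jN_j$. Also by (A2), any one scale always adds $O(N_j)$ cells.

Fix $Q$. By \eqref{chain} and Markov's inequality, the following event has probability at least $1/2$: no $Q'\succ Q$ is active, and for each $j$ the scales other than $\ell_Q$ add at most $4(m+1)\lambda_jN_j$ cells. This event is independent of $U_{\ell_Q}$. It is contained in the event $\mathcal G=\{\#A_j'\le C\lambda_jN_j\text{ for all }j\}$. Therefore $\mathbb P(\{c_Q\in X\}\cap\mathcal G)\ge b_Q^2/(8C_0)$, and
\[
\sum_Qw_Qb_Q^2\le8C_0\,\E\Big(\one_{\mathcal G}\sum_{\xi\in X}w(\xi)\Big).
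\]
This proves \eqref{cl}.
\end{proof}

\subsection{Sufficiency}
\begin{proof}[Proof of Theorem \ref{thm1}(2)]
Let $f_1,\dots,f_m$ be nonzero Schwartz functions, and let $f_0\in L^1\cap L^\infty$.

\textbf{Step 1: discretization.} Take a Whitney partition of unity $(\phi_Q)_{Q\in\Q}$ on $\Omega$, with $\phi_Q$ supported in $B(c_Q,2\ell_Q)$ and $|\partial^\alpha\phi_Q|\lesssim\ell_Q^{-|\alpha|}$. For a cell $\omega$, let $\Delta_\omega$ be the Fourier multiplier given by a real bump function that equals $1$ on $B(c_\omega,\rho\ell_\omega/2)$ and is supported in $B(c_\omega,\rho\ell_\omega)$. The kernel of $\Delta_\omega$ at $y$, multiplied by $\chi_I(y)^2$, is a bounded multiple of a wave packet for the tile $(I,\omega)$. Thus
\[
|\Delta_\omega f(y)|\lesssim a_f(I,\omega)\,\chi_I(y)^{-2}.
\]
In $K_{\sigma\phi_Q}\vec f$ we may replace each $f_j$ by $\Delta_{Q_j}f_j$. The kernel of $K_{\sigma\phi_Q}$ is $O\big(w_Q\prod_{j\ge1}\ell_Q^d\langle\ell_Q(x-y_j)\rangle^{-3D}\big)$. Hence $|K_{\sigma\phi_Q}\vec f|\lesssim w_Q\prod_{j\ge1}a_{f_j}(I,Q_j)$ on each dyadic $I$ of side $1/\ell_Q$.

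By the choice of $\kappa'$, the spectrum of $K_{\sigma\phi_Q}\vec f$ lies in $B(\pi_0c_Q,(2m+1)\ell_Q)$. So in the pairing we may also replace $f_0$ by $\Delta_{Q_0}f_0$. We conclude that
\begin{equation}\label{model}
|\langle K_\sigma\vec f,f_0\rangle|\lesssim\sum_{Q\in\Q}\ \sum_{\ell(I)=1/\ell_Q}w_Q|I|\prod_{j=0}^ma_{f_j}(I,Q_j).
\end{equation}
It suffices to bound an arbitrary finite part of this sum. Let $\I_0$ be the set of cubes $I$ occurring in it.

\textbf{Step 2: the local estimate.} Let $\I\subset\I_0$ consist of subcubes of $J$ with $[f_j]_{r_j,I}\le1$ for all $j$. Write $|I|=\int_J\one_I$, apply Proposition \ref{dec} to each $f_j$, and apply Lemma \ref{samp} at each $x$. The terms with $I\in\I$ are then bounded by a constant times
\[
\sum_{k_0,\dots,k_m\ge0}\int_J\prod_{j=0}^mS_{j,k_j}\,\frac{N_{j,k_j}^{1/r_j'}}{(\log2N_{j,k_j})^2}\,dx .
\]
Distinguishing whether $N\le2^{kr'/2}$, we have $N^{1/r'}(\log2N)^{-2}\lesssim2^{k/2}+N^{1/r'}(k+1)^{-2}$. By H\"older's inequality, the last display is at most a constant times
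\[
|J|\prod_{j=0}^m\sum_{k\ge0}(k+1)^{1/2}2^{-k}\cdot2^k(k+1)^{-2}\lesssim|J| .
\]

\textbf{Step 3: stopping cubes.} Declare the maximal cubes of $\I_0$ to be stopping cubes. The children of a stopping cube $J$ are the maximal $I\in\I_0$, $I\subset J$, with $[f_j]_{r_j,I}>C_1[f_j]_{r_j,J}$ for some $j$. They are stopping cubes in turn. By \eqref{t2},
\[
[f]_{r,I}^r\lesssim\inf_I\M(|f|^r\one_{3J})+[f]_{r,J}^r .
\]
For large $C_1$, the weak type $(1,1)$ of $\M$ shows that the children cover at most half of $J$. Let $E_J$ be the uncovered part. These sets are pairwise disjoint. Group the cubes of $\I_0$ by the smallest stopping cube containing them. By Step 2 and homogeneity, the finite part of \eqref{model} is at most a constant times
\begin{equation}\label{sparse}
\sum_J|E_J|\prod_{j=0}^m[f_j]_{r_j,J}.
\end{equation}
Together with \eqref{t1}, this proves \eqref{max}. For $1<p<r_0'$, duality and the maximal theorem give \eqref{bd}.

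\textbf{Step 4: the case $p\le1$.} Let $\Phi=\prod_{j\ge1}\M_{r_j}f_j$ and $u_J=\prod_{j\ge1}[f_j]_{r_j,J}$. By \eqref{t1}, $\Phi(y)\gtrsim u_J\langle(y-x_J)/\ell(J)\rangle^{-md}$. Since $D>d+2md$, every $f_0$ with $|f_0|\le\Phi^{p-1}$ satisfies $[f_0]_{r_0,J}\lesssim u_J^{p-1}$. For such $f_0$, the sum \eqref{sparse} is $\lesssim\sum_J|E_J|u_J^p\lesssim\int\Phi^p$. Taking the supremum over compactly supported $f_0$ gives $\int|K_\sigma\vec f|\,\Phi^{p-1}\lesssim\int\Phi^p$. Finally,
\[
\int|K_\sigma\vec f|^p\le\Big(\int|K_\sigma\vec f|\,\Phi^{p-1}\Big)^p\Big(\int\Phi^p\Big)^{1-p}\lesssim\int\Phi^p\lesssim\prod_{j=1}^m\|f_j\|_{p_j}^p .\qedhere
\]
\end{proof}

\subsection{Necessity}
Theorem \ref{thm1}(1) is the case of the following proposition in which $\mu_j$ is the counting measure on $A_j$.

\begin{proposition}\label{test}
Suppose that $S_\kappa(\delta,w)$ is bounded at a Banach tuple, and let $\kappa'=\kappa/(8m+8)$. For every $\frac12$-separated set $X$ and all finite positive measures $\mu_j$ on $\rd$,
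\begin{equation}\label{meas}
\sum_{\xi\in X}w(\xi)\prod_{j=0}^m\mu_j\big(B(\xi_j,\kappa'\delta(\xi))\big)^{1/2}\lesssim\prod_{j=0}^m\mu_j(\rd)^{1/2}.
\end{equation}
\end{proposition}
\begin{proof}
The best constants $C_\alpha$ make $S_\kappa(\delta,w)$ a Fr\'echet space, on which the operator norm is a lower semicontinuous seminorm. By Baire's theorem it is bounded on bounded sets of symbols.

Only finitely many balls occur in \eqref{meas}, so we may assume that each $\mu_j$ has finite support. With independent standard complex Gaussians $g_{j,a}$, let
\[
F_j(x)=\sum_ag_{j,a}\,\mu_j(\{a\})^{1/2}e^{2\pi ia\cdot x}.
\]
Let $F_{j,\xi}$ be the part of this sum with $a\in B(\xi_j,\kappa'\delta(\xi))$. The process $G_\xi=\overline{F_{0,\xi}}\prod_{j\ge1}F_{j,\xi}$ is stationary and has spectrum in $B(0,\kappa\delta(\xi)/8)$. Let $\beta_\xi$ be an $L^1$-normalized dilate of a fixed even Schwartz function, with $\widehat{\beta_\xi}=1$ on that ball and $\widehat{\beta_\xi}=0$ outside its double. Put $b_\xi=\beta_\xi*(\overline{G_\xi}/|G_\xi|)$, with $0/0=0$. By stationarity and independence,
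\[
\E\big(b_\xi(x)G_\xi(x)\big)=\E|G_\xi(x)|=c\prod_{j=0}^m\mu_j\big(B(\xi_j,\kappa'\delta(\xi))\big)^{1/2}.
\]

Take a smooth $\psi$ supported in $B(0,1/4)$ and equal to $1$ on $B(0,1/8)$. Define
\[
\sigma(x,\zeta)=\sum_{\xi\in X}w(\xi)\,b_\xi(x)\,\psi\Big(\frac{\zeta-\xi}{\delta(\xi)}\Big).
\]
The terms have disjoint supports in $\zeta$, so $\sigma$ lies in a fixed bounded subset of $S_\kappa(\delta,w)$. Let $f_j=\varphi(\cdot/R)F_j$, where $\varphi\ge0$ is a nonzero Schwartz function with compact spectrum and $R$ is large.

Consider the term of $\E\langle K_\sigma\vec f,f_0\rangle$ indexed by $\xi$. The processes $F_j-F_{j,\xi}$ have mean zero. They are independent of each other and of all the $F_{i,\xi}$, so they do not contribute. On the remaining frequencies the cutoff equals $1$. This term is therefore
\[
w(\xi)\int\varphi(x/R)^{m+1}\,\E\big(b_\xi(x)G_\xi(x)\big)\,dx .
\]
So the whole expectation is a constant multiple of $R^d$ times the left side of \eqref{meas}. On the other hand, with $p_0=p'$, it is at most a constant times
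\[
\E\prod_{j=0}^m\|f_j\|_{p_j}\le\prod_{j=0}^m\big(\E\|f_j\|_{p_j}^{p_j}\big)^{1/p_j}\lesssim R^d\prod_{j=0}^m\mu_j(\rd)^{1/2}.\qedhere
\]
\end{proof}

\begin{remark}\label{ex}
Let $X$ be $1$-carried by $A_0,\dots,A_m$, and attach to each $\xi\in X$ a nearest point of each $A_j$.

(a) Let $d=1$ and $w=1$, and let $\Gamma$ be a $k$-dimensional subspace on which any $k$ of the $\xi_j$ are coordinates. Two points with the same attached points for $k$ indices lie within $O(\max\delta)$ of each other. For large $L$ this gives $\N_{1,L}\le\prod_{j\in S}N_j$ whenever $\#S=k$. Hence \eqref{suf} holds, with $r_j=2$, under the condition $k<(m+1)/2$ of \cite{MTT}. For $m=2$ and $k=1$ it holds whenever $\sum1/r_j'>1$, which gives the Lacey--Thiele range $p_1,p_2>1$, $2/3<p<\infty$. For $k=(m+1)/2$ we obtain \eqref{nec}, yet Corollary \ref{cor} shows that the class is unbounded. So the logarithms in \eqref{suf} cannot be omitted.

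(b) Let $\delta$ be arbitrary, and suppose that $\int_\Omega w^q\delta^{-md}<\infty$ with $1\le q<2m/(m-1)$. For $L=2m$, any $m$ attached points determine $\xi\in X$, so $\#X\le\prod_jN_j^{m/(m+1)}$. Also $\sum_Xw^q\lesssim1$. H\"older's inequality gives \eqref{suf} with all $r_j<2$. For $\delta\equiv1$ this is the exponent found in \cite{GHS,GHHP}.
\end{remark}

\begin{remark}
On a unit cube, $\M f$ is controlled by the maximal function of the nearby part of $f$ and the discrete maximal function of its integrals over unit cubes. So $\M_r$ is bounded on the Wiener amalgam space $W(L^p,L^q)$ for $p,q>r$. By \eqref{max}, $K_\sigma$ then maps $\prod_jW(L^{p_j},L^{q_j})$ to $W(L^p,L^q)$ whenever both tuples satisfy the H\"older relation, $p_j,q_j>r_j$, and $1<p,q<r_0'$.
\end{remark}

\section{Self-improvement of the counting inequality}

In this section $\rmd$ is embedded in $(\rd)^{m+1}$ by $\xi\mapsto(\xi_0,\dots,\xi_m)$, and $\pi_jy=y_j$ are the coordinate projections. A finite set $Y\subset(\rd)^{m+1}$ is an \emph{$\ep$-copy} if there is a map $\gamma:Y\to\Gamma$ with
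\[
\|(y-y')-(\gamma(y)-\gamma(y'))\|\le\ep\|y-y'\|\qquad(y,y'\in Y).
\]
When $\Sigma$ is a compact manifold, we also require that $\gamma(Y)$ have diameter at most $\ep$.

\begin{theorem}[Power saving]\label{gain}
Assume \eqref{H}, and let $\Gamma\subset\Sigma$ be porous along every critical subspace. There is $\ep>0$ such that every $\ep$-copy satisfies
\[
\#Y\le\prod_{j=0}^m(\#\pi_jY)^{1/2-\ep}.
\]
\end{theorem}

The proof uses probability measures $\mu$ on $(\rd)^{m+1}$ such that
\begin{equation}\label{hyp}
\int\prod_{j=0}^mg_j(y_j)^\theta\,d\mu\le\prod_{j=0}^m\Big(\int g_j(y_j)\,d\mu\Big)^\theta
\end{equation}
for all bounded continuous $g_j\ge0$. This property is invariant under translations and dilations of $\mu$.

\subsection{Rigidity}
\begin{lemma}\label{rigid}
Assume \eqref{H}. Let $\mu$ have finite second moment and satisfy \eqref{hyp} with $\theta=1/2$. Suppose that the affine hull of its support is a translate of a tangent subspace $V$. Then $V$ is critical, and $\mu$ is a nondegenerate Gaussian measure on that translate.
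\end{lemma}
\begin{proof}
Translate so that $\mu$ has mean zero. Give $V$ the Euclidean structure in which the covariance of $\mu$ is the identity. Let $\Pi_j$ be the orthogonal projection of $V$ with kernel $V\cap\ker\pi_j$. It has rank $\dim\pi_jV$, and on $V$ the vectors $\Pi_jy$ and $y_j$ determine each other linearly.

\textbf{Step 1: $V$ is critical.} In \eqref{hyp} take $g_j=1+s\phi_j$, where $\phi_j(y_j)$ is bounded, continuous and of mean zero. The terms of order $s^2$ give
\[
\Big\|\sum_j\phi_j\Big\|_{L^2(\mu)}^2\le2\sum_j\|\phi_j\|_{L^2(\mu)}^2 .
\]
By density this holds for $\phi_j=\langle\Pi_jv,y\rangle$, $v\in V$. With $S=\sum_j\Pi_j$, it reads $\|Sv\|^2\le2\langle Sv,v\rangle$, so $S\le2\,\mathrm{Id}$. But $\operatorname{tr}S\ge2\dim V$ by \eqref{H}. Hence $S=2\,\mathrm{Id}$ and $V$ is critical.

\textbf{Step 2: an identity for the heat flow.} Let $h_t$ and $h_{t,j}$ be the centered Gaussian densities of covariance $t\,\mathrm{Id}$ on $V$ and on $\Pi_jV$. Step 1 gives $h_t(z)=\prod_jh_{t,j}(\Pi_jz)^{1/2}$. Put $H_t=\mu*h_t$ and $H_{t,j}=(\Pi_j\mu)*h_{t,j}$. By \eqref{hyp},
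\[
H_t(z)\le\prod_jH_{t,j}(\Pi_jz)^{1/2}\qquad(z\in V,\ t>0).
\]
The left side has integral $1$. By Lemma \ref{BL}, the right side has integral at most $1$. So equality holds everywhere.

Let $u=\log H_t$ and $u_j=\log H_{t,j}\circ\Pi_j$, so that $u=\frac12\sum_ju_j$. Each of these functions solves $2\partial_tu=\Delta u+\|\nabla u\|^2$. Comparing the equations gives $\|\nabla u\|^2=\frac12\sum_j\|\nabla u_j\|^2$. Since $\nabla u_j\in\Pi_jV$, we find
\[
\frac12\sum_j\|\nabla u_j-\Pi_j\nabla u\|^2=\frac12\sum_j\|\nabla u_j\|^2-2\|\nabla u\|^2+\|\nabla u\|^2=0 .
\]
Thus $\Pi_j\nabla u$ depends only on $\Pi_jz$, and the Hessian of $u$ commutes with every $\Pi_j$.

\textbf{Step 3: $u$ is quadratic.} Let $T$ be the third derivative of $u$ at some point, viewed as a symmetric trilinear form. By Step 2, $\Pi_j$ can be moved from any argument of $T$ to any other. Hence
\[
T(\Pi_i\Pi_ja,b,c)=T(a,\Pi_ib,\Pi_jc)=T(\Pi_j\Pi_ia,b,c).
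\]
The space $Z=\{a:T(a,\cdot,\cdot)=0\}$ is therefore invariant under all $\Pi_j$ and contains the ranges of their commutators. So the $\Pi_j$ preserve $Z^\perp$ and commute on it. If $Z^\perp\neq0$, they have a common eigenvector $a$. As $Sa=2a$, exactly two of the vectors $\pi_ja$ are nonzero. This contradicts the strict part of \eqref{H}. Hence $T=0$ and $H_t$ is Gaussian. Dividing its Fourier transform by that of $h_t$, we see that $\mu$ is Gaussian. Its covariance is the identity.
\end{proof}

\subsection{Proof of Theorem \ref{gain}}
Suppose that the theorem fails along a sequence $\ep\to0$. For each such $\ep$, take a counterexample $Y$ and put $\theta=1/2-\ep$.

\textbf{Step 1: an extremal measure.} Maximize $\sum_{y\in Y}\prod_j\nu_j(y_j)^\theta$ over all probability vectors $\nu_j$ on $\pi_jY$. Uniform vectors show that the maximum $Z$ exceeds $1$. For maximizing $\nu_j$ define
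\[
\mu(\{y\})=Z^{-1}\prod_j\nu_j(y_j)^\theta\qquad(y\in Y).
\]
This probability measure is not a point mass, since $Z>1$. By maximality and homogeneity,
\[
\int\prod_jg_j(y_j)^\theta\,d\mu\le\prod_j\Big(\int g_j\,d\nu_j\Big)^\theta
\]
for all $g_j\ge0$, with equality when every $g_j\equiv1$. Differentiating at that point shows that $\nu_j$ is the $j$th marginal of $\mu$. So $\mu$ satisfies \eqref{hyp}, for all $g_j\ge0$.

\textbf{Step 2: normalization.} Choose $y^*\in Y$ minimizing $s^2=\int\|y-y^*\|^2d\mu$. Averaging over $y^*$ shows that $s^2$ is at most twice the variance of $\mu$, and $s>0$. Let $\mu_\ep$ be the image of $\mu$ under $y\mapsto(y-y^*)/s$. It has second moment $1$ and variance at least $1/2$. Each point $y$ of its support lies within $\ep\|y\|$ of a point of
\[
\Gamma_\ep=(\gamma(Y)-\gamma(y^*))/s .
\]

\textbf{Step 3: no variance escapes.} The unit tangent vectors of $\Sigma$ form a compact set. By \eqref{H}, each has at least three nonzero components. As $\ep\to0$, the directions of the nonzero points of $\Gamma_\ep$ approach this set uniformly. In the manifold case this holds because they are directions of short secants. Hence there is $c>0$ such that, for small $\ep$, each $y$ in the support of $\mu_\ep$ has three components with $\|y_j\|\ge c\|y\|$.

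Apply \eqref{hyp} with three of the $g_j$ equal to the indicator of $\{\|y_j\|>cR\}$ and the others equal to $1$. By Chebyshev's inequality,
\[
\mu_\ep(\|y\|>R)\lesssim R^{-6\theta}\le R^{-5/2}\qquad(R\ge1,\ \ep\le1/12).
\]
So $\|y\|^2$ is uniformly integrable. Along a subsequence, $\mu_\ep$ converges weakly to a probability measure $\mu_0$ with second moment $1$ and variance at least $1/2$. It satisfies \eqref{hyp} with $\theta=1/2$.

\textbf{Step 4: the contradiction.} Every point of the support of $\mu_0$ is a limit of points of $\Gamma_\ep$. Hence the support lies in $\Sigma$ in the linear case. In the manifold case we may assume that $\gamma(y^*)$ converges, and the support lies in the tangent space at the limit. Since $\mu_0$ is not a point mass, Lemma \ref{rigid} shows that its support is all of $y^0+V$ for some point $y^0$ and some critical $V$.

The functions $\dist(\cdot,\Gamma_\ep)$ are $1$-Lipschitz and tend to $0$ at each point of $y^0+V$. They therefore tend to $0$ uniformly on a unit disc of that plane. Undoing the dilation, we see that $\Gamma$ is not porous along $V$. This contradicts the hypothesis. \qed

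\section{Return to the boundedness of operators}

\subsection{Proof of Theorem \ref{thm2}}
Here $\delta=\dist(\cdot,\Gamma)$ and $w=1$.

\textbf{The proof of (ii)$\Longrightarrow$(iii).} Let $X$ be $L$-separated and $1$-carried by $A_0,\dots,A_m$. For $\xi\in X$ choose a nearest point $\gamma(\xi)\in\Gamma$, and choose $y(\xi)\in\prod_jA_j$ with $|y_j(\xi)-\xi_j|\le\delta(\xi)$. In $(\rd)^{m+1}$, both points lie within $C\delta(\xi)$ of $\xi$. For distinct $\xi,\zeta\in X$ it follows that
\[
\|y(\xi)-y(\zeta)\|\ge(L-2C)\max(\delta(\xi),\delta(\zeta)).
\]
Let $\ep$ be given by Theorem \ref{gain}. For large $L$, the map $y$ is injective and its image is an $\ep$-copy. In the manifold case, we first split $X$ into $O(1)$ parts on which $\gamma$ varies by at most $\ep$. Thus $\#X\lesssim\prod_j(\#A_j)^{1/2-\ep}$.

\textbf{The proof of (iii)$\Longrightarrow$(iv)$\Longrightarrow$(i).} Apply Theorem \ref{thm1}(2) with all $r_j=r$, where $\max(\theta,0)<1/r'<1/2$. The resulting range contains the Banach tuple $p_j=2m$, $p=2$.

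\textbf{The proof of (i)$\Longrightarrow$(ii).} Suppose that $\Gamma$ is not porous along a critical $V$. For every $\tau>0$ there is then a disc $\zeta+(V\cap B(0,s))$ on which $\delta\le\tau s$. Passing to subdiscs, we may assume in the manifold case that $s$ is as small as we wish. The inequality \eqref{meas} is unchanged by translations and dilations, so we use coordinates in which $\zeta=0$ and $s=1$.

Choose $i\ge1$ with $\pi_iV\ne0$. Let $e\in\rmd$ be a unit vector with $e_i\in\pi_iV$ and $e_j=0$ for the other $j\ge1$. Only two of the vectors $\pi_je$ are nonzero, so $e$ is not tangent. Hence there is $0<c<1$, independent of the disc, such that no secant $v$ of $\Sigma$ satisfies $|v-te|\le2ct$ with $0<t\le1$. It follows that
\[
ct\le\delta(v+te)\le2t\qquad(v\in V\cap B(0,1),\ \ \tau/c\le t\le1).
\]

Fix a positive integer $R$, put $t_l=(c/8)^l$ for $1\le l\le R$, and take $\tau\le ct_R$. Let $X_l$ consist of the points $v+t_le$, where $v$ runs over a maximal subset of $V\cap B(0,1)$ with mutual distances at least $2t_l$. Then $\#X_l\sim t_l^{-\dim V}$. The values of $\delta$ on different $X_l$ differ by a factor of at least $4$, so $X=\bigcup_lX_l$ is $\frac12$-separated.

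Let $\lambda_j$ be the Lebesgue measure on $\pi_jV\cap B(0,m+2)$, understood as a unit mass if $\pi_jV=0$. Take $\mu_j=\lambda_j$ for $j\ge1$. Let $\mu_0$ be the average of the translates of $\lambda_0$ by $t_l\pi_0e$, $1\le l\le R$. The right side of \eqref{meas} is $O(1)$. Since $V$ is critical, the left side is at least a constant times
\[
\sum_{l=1}^Rt_l^{-\dim V}\,R^{-1/2}\prod_{j=0}^mt_l^{\frac12\dim\pi_jV}=R^{1/2}.
\]
For large $R$ this contradicts Proposition \ref{test}. \qed

\subsection{Proof of Corollary \ref{cor}}
If $V\subset W$ has dimension $n\ge1$, at most $k-n$ of the $2k$ functionals $\pi_j$ vanish on $V$. So $\sum_j\dim\pi_jV\ge k+n$. Hence \eqref{H} holds, and $W$ is the only critical subspace. Sufficiency follows from Theorem \ref{thm2}.

For necessity we use quadratic modulations, the well-known obstruction at this dimension (see \cite{DPT,DT}). Pick $v\in W$ with $v_j\ne0$ for $0\le j\le m$. The form $q(t)=\sum_{j\ge1}v_jt_j^2$ is nondegenerate on $v^\perp$. Indeed, a vector in its radical is a multiple of $(1,\dots,1)$, which is not in $v^\perp$ because $v_0\ne0$. The Fourier transform of $e^{\pi iq}$ on $v^\perp$ is therefore a nonzero multiple of $e^{-\pi iq^*}$, where $q^*$ is a real quadratic form.

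Let $\xi'$ and $\xi''$ be the orthogonal projections of $\xi$ onto $W\cap v^\perp$ and $W^\perp$. Both spaces have dimension $k-1$. Take nonzero bump functions $\phi,\psi\ge0$ on them, with $\psi$ supported in an annulus, and set
\[
\sigma_R(\xi)=e^{\pi iq^*(\xi'+\xi'')}\sum_{l=1}^R\phi(2^{-l}\xi')\,\psi(2^l\xi'').
\]
On the support of the $l$th term, $\dist(\xi,W)\sim2^{-l}$ and $\|\nabla q^*\|\lesssim2^l$. So $\sigma_R$ satisfies \eqref{mik} relative to $W$, uniformly in $R$. There is a Schwartz function $H$ on $v^\perp$ such that
\[
K_{\sigma_R}\vec f(x)=\int_{v^\perp}H(t)\prod_{j=1}^mf_j(x-t_j)\,dt .
\]
For $t\in v^\perp$ we have $\sum_{j\ge1}v_j(x-t_j)^2=v_0x^2+q(t)$. Test with $f_j(x)=e^{\pi iv_jx^2}\varphi(x/s)$, where $\varphi$ is a bump function, and let $s\to\infty$. At any Banach tuple this gives
\[
\|K_{\sigma_R}\|\gtrsim\Big|\int_{v^\perp}He^{\pi iq}\Big|\sim\Big|\int_{v^\perp}\sigma_Re^{-\pi iq^*}\Big|\sim R .
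\]
By Fatou's lemma, this bound survives multiplication of $\sigma_R$ by a sufficiently wide smooth cutoff. The resulting multiplier has compact support disjoint from $W$, and it satisfies the same uniform estimates.

Suppose that $\Gamma$ is not porous along $W$. Then some translated dilate $\Gamma'\subset W$ of $\Gamma$ satisfies $\dist(\cdot,\Gamma')\le2\dist(\cdot,W)$ on that compact support. Translations and dilations of a multiplier preserve its operator norm. We thus obtain multipliers that satisfy \eqref{mik} for $\Gamma$ with uniform constants and have norms $\gtrsim R$. By Baire's theorem, as in Proposition \ref{test}, some multiplier satisfying \eqref{mik} is unbounded. \qed

\end{document}
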